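\documentclass[11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{claim}{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\vb}{\operatorname{vb}}
\newcommand{\cx}{\preceq_{\mathrm{cx}}}
\newcommand{\bPhi}{\overline{\Phi}}

\begin{document}

\title[Slabs are extremal in Banaszczyk's theorem]{Symmetric slabs are extremal in Banaszczyk's vector balancing theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Banaszczyk's $5K$-theorem states that if a convex body $K$ has Gaussian measure at least $\frac12$, then any finite sequence of vectors in the Euclidean unit ball has a signed sum in $5K$. We determine the best constant in this theorem. It equals $1/\Phi^{-1}(3/4)=1.4826\ldots$ in every dimension, and it is attained by symmetric slabs. No symmetry is assumed on $K$. We also show that the signed sum produced by the Gram--Schmidt walk is dominated in convex order by $\sqrt{\pi/2}$ times a standard Gaussian vector, and this constant is optimal as well.
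\end{abstract}

\maketitle

\section{Introduction}

The vector balancing problem asks how small a sum of given vectors can be made by a choice of signs. Let $B_p^n$ be the unit ball of $\ell_p^n$, and let $K\subset\R^n$ be a closed convex set containing the origin. The vector balancing constant $\vb(B_2^n,K)$ is the infimum of all $c>0$ with the following property: for every $t\geq1$ and all $u_1,\ldots,u_t\in B_2^n$, there is $\epsilon\in\{\pm1\}^t$ such that
$$\sum_{i=1}^t\epsilon_iu_i\in cK.$$

We need some notation to state what is known about this quantity. We write $\gamma_n$ for the standard Gaussian measure on $\R^n$, and $G$ for a random vector with this law. The density and the distribution function of $\gamma_1$ are $\phi$ and $\Phi$. We set $\bPhi=1-\Phi$ and $\Psi(x)=\gamma_1([-x,x])$. Throughout the paper,
$$r:=\Psi^{-1}(1/2)=\Phi^{-1}(3/4)=0.6744\ldots$$
is the half-width of a symmetric slab of measure $\frac12$. The central result of the subject is the $5K$-theorem.

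\begin{thm}[\cite{Ban98}]\label{thm:Ban}
If $K\subset\R^n$ is a convex body with $\gamma_n(K)\geq\frac12$, then $\vb(B_2^n,K)\leq5$.
\end{thm}

For the cube, Theorem \ref{thm:Ban} gives a bound of order $\sqrt{\log n}$. This has been superseded by the proof of the Koml\'os conjecture by Guo, Fang and Lu \cite{GFL}, but Theorem \ref{thm:Ban} remains the standard criterion for a general body. Its proof was simplified in \cite{Sz25}, and it was made algorithmic, with a larger constant, in \cite{DGLN,BDGL}. We know of no improvement of the constant $5$ in this generality. It is the value quoted in the recent accounts \cite{BN,Hol}.

The situation is different for the lattice counterpart of the problem, where the best constant has been known since 1997.

\begin{thm}[\cite{BS97}]\label{thm:BS}
Let $K\subset\R^n$ be closed and convex with $\gamma_n(K)\geq\frac12$, and let $L$ be a lattice containing $n$ linearly independent vectors of $B_2^n$. Then $L+\frac1{2r}K=\R^n$.
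\end{thm}

Slabs show that $\frac1{2r}$ cannot be lowered. Szusterman \cite{Sz24} extended Theorem \ref{thm:BS} to convex sets of any measure $p<\frac12$, and found that slabs are again extremal.

For signs, the slab $\{|x_1|\leq r\}$ and the single vector $e_1$ show that the constant in Theorem \ref{thm:Ban} is at least $1/r=1.4826\ldots$. (For compact examples, take the boxes $[-r',r']\times[-R,R]^{n-1}$ with $r'>r$ and $R$ large.) This leaves the problem of locating the best constant in the interval $[1/r,5]$. Our main result is that the lower bound is the truth.

\begin{thm}\label{thm:main}
Let $K\subset\R^n$ be a closed convex set with $\gamma_n(K)\geq\frac12$. For all $u_1,\ldots,u_t\in B_2^n$ and all $x\in[-1,1]^t$, there is $\epsilon\in\{\pm1\}^t$ such that
$$\sum_{i=1}^t(\epsilon_i-x_i)u_i\in\frac1r\,K.$$
In particular $\vb(B_2^n,K)\leq1/r$, with equality for symmetric slabs of measure $\frac12$.
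\end{thm}

Theorem \ref{thm:main} contains Theorem \ref{thm:BS}, with its constant. Indeed, if $u_1,\ldots,u_n\in L\cap B_2^n$ are linearly independent, then every point of $\R^n$ is congruent modulo $L$ to $\frac12\sum(1-x_i)u_i$ for some $x\in[-1,1]^n$. It is therefore congruent to $\frac12\sum(\epsilon_i-x_i)u_i$ for every choice of signs.

Our second result concerns random signs. For integrable random vectors, write $X\cx Y$ if $\E f(X)\leq\E f(Y)$ for every convex $f:\R^n\to\R$. The Gram--Schmidt walk of Bansal, Dadush, Garg and Lovett \cite{BDGL}, recalled in \S\ref{section:cx}, rounds $x\in[-1,1]^t$ to random signs $\epsilon$ with mean $x$. Harshaw, S\"avje, Spielman and Zhang \cite{HSSZ} proved that $\sum(\epsilon_i-x_i)u_i$ is then $1$-subgaussian. By van Handel's comparison theorem \cite{vH}, it is dominated by $CG$ in convex order for some universal $C$. Ercan \cite{Er} constructed, by another method, random signs with $\sum\epsilon_iu_i\cx\sqrt{6.5}\,G$, which satisfy an $\ell_\infty$ bound and other estimates at the same time. (For symmetric $K$, this bound and the $S$-inequality already lower the constant $5$ to about $3.7$.) We obtain the best value of $C$.

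\begin{thm}\label{thm:cx}
Let $u_1,\ldots,u_t\in B_2^n$ and $x\in[-1,1]^t$, and let $\epsilon$ be the output of the Gram--Schmidt walk started at $x$. Then
$$\sum_{i=1}^t(\epsilon_i-x_i)u_i\cx\sqrt{\pi/2}\;G.$$
\end{thm}

No law on signs can do better, as one sees by taking $t=1$, $u_1=e_1$, $x=0$ and $f(y)=|y_1|$.

The proof of Theorem \ref{thm:main} shares a slicing step with \cite{Sz24}, which builds on \cite{BS97}. There, one argues by induction on the dimension, and the sections of $K$ by lattice hyperplanes are controlled through Ehrhard symmetrization. What remains is an extremal problem over a one-parameter family of cones, which is solved by showing that a certain function has a single critical point. We slice along the faces of the cube $[-1,1]^t$ instead. These faces are bounded, so the induction may stop before it reaches a vertex. As in the recentering procedure of \cite{DGLN}, it can only stop at a section whose Gaussian barycenter is the origin. From that point on we use Theorem \ref{thm:cx}, and we are again left with a one-parameter extremal problem, this time for truncated Gaussians.

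In \S\ref{section:cx} we prove Theorem \ref{thm:cx}. In \S\ref{section:main} we deduce Theorem \ref{thm:main} from it and from Proposition \ref{prop:hit}, which is proved in \S\ref{section:hit}. Sets of measure other than $\frac12$ and some open questions are discussed in \S\ref{section:remarks}. Three standard facts are proved in the appendix.

\section{Proof of Theorem \ref{thm:cx}}\label{section:cx}

For a subspace $V\subset\R^n$, let $P_V$ be the orthogonal projection onto $V$, let $\gamma_V$ be the standard Gaussian measure on $V$, and let $G_V$ have law $\gamma_V$. When $V=\{0\}$, $\gamma_V$ is the Dirac mass. For $y\in\R^t$ put $Uy=\sum y_iu_i$. An index $i$ is \emph{alive} at $y\in[-1,1]^t$ if $|y_i|<1$, and $V(y)$ denotes the span of the vectors $u_i$ with $i$ alive.

One step of the Gram--Schmidt walk from $y$ goes as follows. The \emph{pivot} $j$ is the largest alive index. Let $W$ be the span of the $u_i$ with $i\neq j$ alive. Choose, by a fixed rule, a vector $d\in\R^t$ supported on the alive indices with $d_j=1$ and $Ud=P_{W^\perp}u_j$. The line $y+\R d$ meets the cube in a segment, and the walk jumps to one of its two endpoints, with the probabilities that make the mean equal to $y$. Each step lowers the number of alive indices, and the output $\epsilon$ is the vertex at which the walk ends.

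We shall couple the walk with a Gaussian vector. The coupling comes from a one-dimensional lemma, based on the innovation process of filtering theory. Let $\W$ be the law of a standard Brownian motion $(B_s)_{0\leq s\leq1}$, with filtration $(\mathcal B_s)$. Put $S=\operatorname{sign}(B_1)$, and for $z\in[-1,1]$ let $\W_z$ be the probability measure $(1+zS)\,\W$.

\begin{lem}\label{lem:BM}
Let $|z|<1$ and $0\leq\tau<\tau'\leq1$. There is a $\mathcal B_{\tau'}$-measurable random variable $g$ which, under $\W_z$, is standard Gaussian and independent of $\mathcal B_\tau$, and which satisfies
$$\E_{\W}(Sg)\geq\sqrt{2/\pi}\,\sqrt{\tau'-\tau}.$$
\end{lem}

\begin{proof}
Expectations in this proof are taken under $\W$. For $s<1$, the martingale $M_s=\E(S\,|\,\mathcal B_s)$ equals $2\Phi(B_s/\sqrt{1-s})-1$. Thus $dM_s=H_s\,dB_s$, where
$$H_s=\frac{2}{\sqrt{1-s}}\,\phi\Big(\frac{B_s}{\sqrt{1-s}}\Big),\qquad 0<H_s\leq\frac1{\sqrt{1-s}},\qquad\E H_s=2\phi(0)=\sqrt{2/\pi}.$$
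The density process of $\W_z$ is $1+zM_s\in[1-|z|,1+|z|]$. By Girsanov's theorem,
$$\tilde B_s=B_s-\int_0^s\frac{zH_\sigma}{1+zM_\sigma}\,d\sigma$$
is a $(\mathcal B_s)$-Brownian motion under $\W_z$. Take $g=(\tilde B_{\tau'}-\tilde B_\tau)/\sqrt{\tau'-\tau}$. Since $S=\int_0^1H_s\,dB_s$ and $\E(S\,|\,\mathcal B_s)=M_s$,
$$\sqrt{\tau'-\tau}\;\E(Sg)=\int_\tau^{\tau'}\E\Big(H_s-\frac{zH_sM_s}{1+zM_s}\Big)ds=\int_\tau^{\tau'}\E\,\frac{H_s}{1+zM_s}\,ds.$$
The reflection $B\mapsto-B$ preserves $H_s$ and changes the sign of $M_s$. Hence
$$\E\,\frac{H_s}{1+zM_s}=\E\,\frac{H_s}{1-z^2M_s^2}\geq\E H_s=\sqrt{2/\pi}.\qedhere$$
\end{proof}

Suppose that $x$ is not a vertex, and let $j$ be the pivot at $x$. Let $y^0=x,y^1,\ldots,y^T$ be the positions of the walk up to the first time $T\geq1$ at which $j$ is no longer alive. We call this the first \emph{phase}. The pivot is $j$ throughout the phase, and there are finitely many possible trajectories. Let $\mathcal F_k$ be the $\sigma$-field generated by $y^0,\ldots,y^{\min(k,T)}$, and $\mathcal F$ the one generated by the whole phase. Put $z_k=y^k_j$ and $\zeta=z_T\in\{\pm1\}$. On the event $\{k<T\}\in\mathcal F_k$, we have $|z_k|<1$ and $\E(\zeta\,|\,\mathcal F_k)=z_k$.

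For $0\leq k<T$, let $W_k$ be the span of the $u_i$ with $i\neq j$ alive at $y^k$, and put $W_{-1}=V(x)$. These subspaces decrease. Set
$$E_k=W_{k-1}\cap W_k^\perp,\qquad w_k=P_{E_k}u_j,\qquad\tau_k=\sum_{l=0}^k|w_l|^2,\qquad\tau_{-1}=0.$$
Then $V(x)$ is the orthogonal sum of $E_0,\ldots,E_{T-1}$ and $W_{T-1}$. In particular $P_{W_k^\perp}u_j=w_0+\cdots+w_k$, and $\tau_k\leq1$. As in \cite{HSSZ}, summation by parts gives the displacement during the phase:
\begin{equation}\label{eq:Y}
Y:=U(y^T-x)=\sum_{k<T}(z_{k+1}-z_k)(w_0+\cdots+w_k)=\sum_{k<T}(\zeta-z_k)\,w_k.
\end{equation}

\begin{lem}\label{lem:phase}
Let $N$ be a standard Gaussian vector in $\R^n$, independent of the walk. Then $\sqrt{2/\pi}\,Y+P_{W_{T-1}}N\cx G_{V(x)}$.
\end{lem}

\begin{proof}
Enlarge the probability space by a path $B$ whose conditional law given $\mathcal F$ is $\W_\zeta$. Since $\W_z$ is affine in $z$, the conditional law of $B$ given $\mathcal F_k$ is $\W_{z_k}$ on $\{k<T\}$. Let $N,N_0,N_1,\ldots$ be independent standard Gaussian vectors in $\R^n$, independent of the walk and of $B$.

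We define vectors $\Gamma_k\in E_k$. Fix an atom of $\mathcal F_k$ contained in $\{k<T\}$. On it, $z_k,\tau_{k-1},\tau_k,E_k$ and $w_k$ are constant. If $w_k=0$, put $\Gamma_k=P_{E_k}N_k$. Otherwise, let $g_k$ be the functional of $B$ given by Lemma \ref{lem:BM} for the parameters $(z_k,\tau_{k-1},\tau_k)$. Put
$$\hat w_k=\frac{w_k}{|w_k|},\qquad\kappa_k=\frac{\sqrt{2/\pi}\,|w_k|}{\E_{\W}(Sg_k)}\in(0,1],$$
and
$$\Gamma_k=\Big(\kappa_kg_k+\sqrt{1-\kappa_k^2}\,\langle N_k,\hat w_k\rangle\Big)\hat w_k+P_{E_k\cap w_k^\perp}N_k.$$
For $k\geq T$, put $E_k=\{0\}$ and $\Gamma_k=0$.

On the atom fixed above, $\Gamma_0,\ldots,\Gamma_{k-1}$ are functions of $(B_s)_{s\leq\tau_{k-1}}$ and of $N_0,\ldots,N_{k-1}$. By Lemma \ref{lem:BM}, the conditional law of $\Gamma_k$ given $\mathcal F_k$ and $\Gamma_0,\ldots,\Gamma_{k-1}$ is therefore $\gamma_{E_k}$. Successive conditioning shows that, for every $\theta\in\R^n$,
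$$\E\Big[e^{\mathrm i\langle\theta,P_{W_{T-1}}N\rangle+\frac12|P_{W_{T-1}}\theta|^2}\prod_{k=0}^{t-1}e^{\mathrm i\langle\theta,\Gamma_k\rangle+\frac12|P_{E_k}\theta|^2}\Big]=1.$$
The squared norms in the exponents add up to the constant $|P_{V(x)}\theta|^2$. Hence
$$\Gamma:=\sum_{k<T}\Gamma_k+P_{W_{T-1}}N$$
has law $\gamma_{V(x)}$.

Now condition on the whole phase. Since $\E_\W\big((1+z_kS)g_k\big)=0$,
$$\E(g_k\,|\,\mathcal F)=\E_\W\big((1+\zeta S)g_k\big)=(\zeta-z_k)\,\E_\W(Sg_k).$$
Thus $\E(\Gamma_k\,|\,\mathcal F)=\sqrt{2/\pi}\,(\zeta-z_k)w_k$ for all $k<T$, including those with $w_k=0$. By \eqref{eq:Y},
$$\E(\Gamma\,|\,\mathcal F,N)=\sqrt{2/\pi}\,Y+P_{W_{T-1}}N,$$
and Jensen's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cx}]
Recall that $G_{W'}\cx G_W$ whenever $W'\subset W$. It is thus enough to prove the stronger statement
\begin{equation}\label{eq:cxV}
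\sqrt{2/\pi}\;U(\epsilon-x)\cx G_{V(x)}.
\end{equation}
We use induction on the number of indices alive at $x$. If there are none, both sides vanish. Otherwise, given the first phase, the rest of the walk is the walk started at $y^T$. This point has fewer alive indices, and $V(y^T)\subset W_{T-1}$. For convex $f$, the induction hypothesis (applied conditionally on $\mathcal F$) and Lemma \ref{lem:phase} give
$$\E f\big(\sqrt{2/\pi}\,U(\epsilon-x)\big)\leq\E f\big(\sqrt{2/\pi}\,Y+P_{W_{T-1}}N\big)\leq\E f(G_{V(x)}).\qedhere$$
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{section:main}

Call a closed convex set $K\subset\R^n$ \emph{centered} if $\int_Kx\,d\gamma_n(x)=0$, and put
$$\rho:=r\sqrt{\pi/2}=0.8453\ldots$$
The passage from Theorem \ref{thm:cx} to Theorem \ref{thm:main} relies on the following statement.

\begin{prop}\label{prop:hit}
Let $K\subset\R^n$ be a centered closed convex set with $\gamma_n(K)\geq\frac12$. Let $X$ be a random vector with finitely many values such that $X\cx\rho G$. Then $\PP(X\in K)>0$.
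\end{prop}

The value of $\rho$ is the largest possible, as shown by the slab $\{|x_1|\leq r\}$ and $X=\pm r'e_1$ with $r'>r$. Statements of this type with non-optimal constants, for subgaussian $X$, appear in \cite{DGLN}. In the converse direction, it is shown in \cite{Er} that a compact set which meets every bounded open convex set of measure at least $\frac12$ supports a law dominated by $G$.

We prove Proposition \ref{prop:hit} in \S\ref{section:hit}.

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Proposition \ref{prop:hit}]
After rescaling, we may assume that $u_i\in rB_2^n$, and we look for signs with $U(\epsilon-x)\in K$. For $y\in[-1,1]^t$, consider the section
$$K(y)=\big(K-U(y-x)\big)\cap V(y).$$
Call $y$ \emph{good} if $\gamma_{V(y)}(K(y))\geq\frac12$. Ehrhard symmetrization shows that a closed convex set of measure at least $\frac12$ keeps this property when it is intersected with a linear subspace (Fact \ref{fact:section}). In particular, $x$ is good.

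Choose a good point $y$ with as few alive indices as possible. Let $V=V(y)$, and let $F$ be the closed face of the cube which contains $y$ in its relative interior. For $y'\in F$ we have $U(y'-y)\in V$, so that
$$A(y'):=\big(K-U(y'-x)\big)\cap V=K(y)-U(y'-y).$$
The function $y'\mapsto\gamma_V(A(y'))$ is continuous. Let $y^*$ be a point where it attains its maximum on $F$. This maximum is at least $\frac12$, and $K(y^*)=A(y^*)\cap V(y^*)$, so $y^*$ is good by Fact \ref{fact:section}. By the choice of $y$, the point $y^*$ lies in the relative interior of $F$. Hence $V(y^*)=V$ and $K(y^*)=A(y^*)$.

If $V=\{0\}$, then $0\in K(y^*)$ and all the alive vectors vanish, so any vertex of $F$ will do. Suppose that $V\neq\{0\}$. Since $U$ maps the directions of $F$ onto $V$, the function $v\mapsto\gamma_V(K(y^*)-v)$ on $V$ has a local maximum at $0$. Its gradient there is $\int_{K(y^*)}v\,d\gamma_V(v)$. Thus $K(y^*)$ is centered in $V$.

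Run the Gram--Schmidt walk from $y^*$. The vector $X=U(\epsilon-y^*)$ takes finitely many values, all in $V$. By \eqref{eq:cxV}, applied to the vectors $u_i/r$, we have $X\cx\rho G_V$. Proposition \ref{prop:hit}, applied in $V$, gives an outcome $\epsilon$ with
$$U(\epsilon-y^*)\in K(y^*)\subset K-U(y^*-x).$$
For this outcome, $U(\epsilon-x)\in K$.
\end{proof}

\section{Proof of Proposition \ref{prop:hit}}\label{section:hit}

Let $R=\bPhi/\phi$ be the Mills ratio. It is a decreasing, log-convex bijection from $\R$ onto $(0,\infty)$ (Fact \ref{fact:mills}), and $R(0)=\sqrt{\pi/2}$. Define $r_0>0$, $p_0$ and $\Delta$ by
$$R(r_0)=\sqrt{2/\pi},\qquad p_0=\Psi(r_0),\qquad\Delta=\sqrt{2/\pi}-r_0.$$
Their approximate values are $0.651$, $0.485$ and $0.147$. We shall use that
\begin{equation}\label{eq:r}
r_0<r\leq R(r).
\end{equation}
To check this, note that $R(r)=1/(4\phi(r))$. The second inequality then follows from $r\phi(r)\leq\int_0^r\phi=\frac14$. The first one is equivalent to $e^{r^2/2}<4/\pi$, which holds because $r^2/2<0.23$ and $\log(4/\pi)>0.24$. From \eqref{eq:r} we also get $r<R(r_0)=\sqrt{2/\pi}$, that is, $\rho<1$.

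We first reduce Proposition \ref{prop:hit} to the following bound on the measure of a polyhedron.

\begin{lem}\label{lem:poly}
Let $X\cx G$ take the values $x_1,\ldots,x_m$, each with positive probability. Let $\theta_1,\ldots,\theta_m$ be unit vectors, and let $c_i<\langle\theta_i,x_i\rangle$ for each $i$. Then
$$\gamma_n\big(\{x:\langle\theta_i,x\rangle\leq c_i-\Delta\text{ for all }i\}\big)\leq p_0.$$
\end{lem}

The reduction uses two claims. The first controls the effect of moving the facets of a polyhedron. It is proved by integrating along outer normal rays, as in Nazarov's work on Gaussian perimeter \cite{Naz}.

\begin{claim}\label{claim:facets}
Let $P=\bigcap_{i\leq m}\{\langle\theta_i,x\rangle\leq b_i\}$ and $P'=\bigcap_{i\leq m}\{\langle\theta_i,x\rangle\leq b_i'\}$, where $|\theta_i|=1$. Suppose that $0<\kappa\leq1$ and $\bPhi(b_i)\geq\kappa\bPhi(b_i')$ for all $i$. Then $1-\gamma_n(P)\geq\kappa\,(1-\gamma_n(P'))$.
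\end{claim}

\begin{proof}
Let $A_i$ be the set of $x\notin P'$ for which $i$ is the smallest index $l$ maximizing $\langle\theta_l,x\rangle-b_l'$. The sets $A_i$ partition $\R^n\setminus P'$. Since $\langle\theta_l,\theta_i\rangle\leq1$, we have $A_i+s\theta_i\subset A_i$ for $s\geq0$. So a line parallel to $\theta_i$, parametrized by $\langle\theta_i,x\rangle$, either misses $A_i$ or meets it in a half-line from some $a\geq b_i'$ to $+\infty$. The part of this half-line where $\langle\theta_i,x\rangle>b_i$ lies outside $P$, and its one-dimensional Gaussian measure is $\min(\bPhi(a),\bPhi(b_i))\geq\kappa\bPhi(a)$. By Fubini's theorem, $\gamma_n(A_i\setminus P)\geq\kappa\gamma_n(A_i)$. It remains to sum over $i$.
\end{proof}

\begin{claim}\label{claim:ratio}
For every $b\geq r$,
$$\frac{\bPhi(b)}{\bPhi(b/\rho-\Delta)}\geq\frac{\bPhi(r)}{\bPhi(r_0)}.$$
\end{claim}

\begin{proof}
Write $b=r+s$ with $s\geq0$, so that $b/\rho-\Delta=r_0+s/\rho$. There is equality at $s=0$. As $(\log\bPhi)'=-1/R$, the left-hand side is non-decreasing in $s$ provided that $\rho R(r_0+s/\rho)\leq R(r+s)$. Now
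$$\rho R(r_0+s/\rho)\leq\rho R(r_0+s)\leq\frac{\rho R(r_0)}{R(r)}\,R(r+s)=\frac r{R(r)}\,R(r+s)\leq R(r+s).$$
The first inequality holds because $\rho<1$ and $R$ decreases. The second holds because $r_0<r$ and $R$ is log-convex, and the last is \eqref{eq:r}.
\end{proof}

\begin{proof}[Proof that Lemma \ref{lem:poly} implies Proposition \ref{prop:hit}]
Suppose that none of the values $x_1,\ldots,x_m$ taken by $X$ with positive probability lies in $K$. Let $h_K$ be the support function of $K$. By separation, there are unit vectors $\theta_i$ and $\eta>0$ such that
$$b_i:=h_K(\theta_i)+\eta<\langle\theta_i,x_i\rangle\qquad\text{for all }i.$$
The polyhedron $P=\bigcap_i\{\langle\theta_i,x\rangle\leq b_i\}$ contains $K+\eta B_2^n$. Since $K\neq\R^n$, we get $\gamma_n(P)>\gamma_n(K)\geq\Psi(r)$. Since $K$ is centered, Fact \ref{fact:width} gives $b_i\geq r$ for all $i$.

Put $b_i'=b_i/\rho-\Delta$ and $P'=\bigcap_i\{\langle\theta_i,x\rangle\leq b_i'\}$. Lemma \ref{lem:poly}, applied to $X/\rho$ with $c_i=b_i/\rho$, shows that $1-\gamma_n(P')\geq1-p_0=2\bPhi(r_0)$. By Claim \ref{claim:ratio}, we may use Claim \ref{claim:facets} with $\kappa=\bPhi(r)/\bPhi(r_0)<1$. It yields
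$$1-\gamma_n(P)\geq2\bPhi(r)=1-\Psi(r),$$
a contradiction.
\end{proof}

Next, we reduce Lemma \ref{lem:poly} to an inequality on the line.

\begin{lem}\label{lem:line}
Let $\xi$ be a real random variable with density $q\phi$, where $q:\R\to(0,\infty)$ is log-concave. Then $\PP(\xi\leq\E\xi-\Delta)\leq p_0$.
\end{lem}

The reduction splits $\gamma_n$ into log-concave pieces with controlled barycenters. This device is used by Hua, Song and Tudose \cite[\S3]{HST} in their solution of Talagrand's convexity problem. We need only a one-sided version, which has a short proof.

\begin{proof}[Proof that Lemma \ref{lem:line} implies Lemma \ref{lem:poly}]
Write $\ell_i(x)=\langle\theta_i,x\rangle-c_i$. For $a\in\R^m$, consider the convex function $f_a(x)=\log\sum_ie^{a_i\ell_i(x)}$, and put $J(a)=\E f_a(G)$. The function $J$ is continuously differentiable, and
$$J(a)\geq\E f_a(X)\geq\sum_i\PP(X=x_i)\,\ell_i(x_i)\,a_i.$$
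The coefficient of each $a_i$ on the right is positive. So $J$ attains its minimum over $[0,\infty)^m$ at some point $a$, where $\partial_iJ(a)\geq0$ for all $i$. Define $q_i=e^{a_i\ell_i-f_a}$. These functions are positive and log-concave, their sum is $1$, and
\begin{equation}\label{eq:bary}
\int\ell_i\,q_i\,d\gamma_n=\partial_iJ(a)\geq0.
\end{equation}
Thus $\gamma_n$ is a convex combination of the probability measures $\mu_i$ proportional to $q_i\gamma_n$.

By Pr\'ekopa's theorem that marginals of log-concave functions are log-concave, the variable $\xi=\langle\theta_i,x\rangle$ satisfies the hypothesis of Lemma \ref{lem:line} under $\mu_i$. Its mean is at least $c_i$, by \eqref{eq:bary}. Hence $\mu_i(\{\langle\theta_i,x\rangle\leq c_i-\Delta\})\leq p_0$. The polyhedron of Lemma \ref{lem:poly} therefore has measure at most $p_0$ for each $\mu_i$, and so also for $\gamma_n$.
\end{proof}

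\subsection{Proof of Lemma \ref{lem:line}}

Let $y$ be defined by $\PP(\xi\leq y)=p_0$. We must show that $\E\xi-y\leq\Delta$. We first compare $\xi$ with a standard Gaussian variable conditioned to exceed some $a\in[-\infty,\infty)$. Such a variable has mean $\phi(a)/\bPhi(a)$, and its $p_0$-quantile $M(a)$ is given by
$$\bPhi(M(a))=(1-p_0)\,\bPhi(a).$$

\begin{claim}\label{claim:cross}
There is $a\in[-\infty,\infty)$ such that $\E\xi-y\leq\phi(a)/\bPhi(a)-M(a)$.
\end{claim}

\begin{proof}
Let $f$ be the density of $\xi-y$. Define $M\in\R$ by $R(M)=(1-p_0)/f(0)$, and put
$$\tilde f(x)=(1-p_0)\,\frac{\phi(x+M)}{\bPhi(M)}.$$
Then $\tilde f(0)=f(0)$, and both functions have integral $1-p_0$ on $[0,\infty)$. By continuity they agree at some $x_+>0$. Since $\log(f/\tilde f)$ is concave, we have $f\geq\tilde f$ on $[0,x_+]$ and $f\leq\tilde f$ elsewhere. It follows that
\begin{equation}\label{eq:right}
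\int_0^\infty x\,(f-\tilde f)\,dx=\int_0^\infty(x-x_+)(f-\tilde f)\,dx\leq0.
\end{equation}

It also follows that $\int_{-\infty}^0\tilde f\geq p_0$. Choose $x_-\in[-\infty,0)$ with $\int_{x_-}^0\tilde f=p_0$, and let $\hat f=\tilde f\,\mathbf 1_{(x_-,\infty)}$. With $a=x_-+M$, we have $M=M(a)$, and $\hat f$ is the density of the conditioned Gaussian variable minus $M(a)$. If $x_-=-\infty$, then $f=\hat f$ on $(-\infty,0]$. Otherwise $f\geq\hat f$ on $(-\infty,x_-)$ and $f\leq\hat f$ on $(x_-,0)$, so that
$$\int_{-\infty}^0x\,(f-\hat f)\,dx=\int_{-\infty}^0(x-x_-)(f-\hat f)\,dx\leq0.$$
In both cases, adding \eqref{eq:right} gives $\int xf\,dx\leq\int x\hat f\,dx$, which is the claim.
\end{proof}

For $a=0$ we have $M(0)=r_0$, and the bound in Claim \ref{claim:cross} equals $\Delta$. The next claim therefore completes the proof. It also explains the definition of $r_0$.

\begin{claim}\label{claim:max}
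The function $a\mapsto\phi(a)/\bPhi(a)-M(a)$ attains its maximum on $[-\infty,\infty)$ at $a=0$.
\end{claim}

\begin{proof}
Let $Q:(0,\infty)\to\R$ be the inverse of $-\log\bPhi$, and put $c=-\log(1-p_0)$. If $a=Q(s)$, the conditioned Gaussian variable has the law of $Q(s+\mathcal E)$, where $\mathcal E$ is a standard exponential variable. Moreover $M(a)=Q(s+c)$. By continuity at $a=-\infty$, it suffices to show that
$$D(s)=\int_0^\infty Q(s+v)e^{-v}\,dv-Q(s+c),\qquad s>0,$$
is maximal at $s=\log2$.

The function $Q'=R\circ Q$ is positive and decreasing, so we may differentiate under the integral. At $s=\log2$ we find
$$D'(\log2)=2\int_0^\infty R\,\phi-R(r_0)=2\int_0^\infty\bPhi-\sqrt{2/\pi}=0.$$
In the notation of Fact \ref{fact:mills}, $k:=-Q''=(R_0R_1)\circ Q>0$, and
$$(\log k)'=-\Big(R_1+R_0\,\frac{R_2}{R_1}\Big)\circ Q.$$
The functions $R_0$, $R_1$ and $R_2/R_1$ are positive and decreasing, and $Q$ is increasing. Hence $k$ is log-convex. Writing $Q'(s+v)-Q'(s+c)=\int_v^ck(s+w)\,dw$ and applying Fubini's theorem, we obtain
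$$\frac{D'(s)}{k(s+c)}=\int_0^c(1-e^{-w})\,\frac{k(s+w)}{k(s+c)}\,dw-\int_c^\infty e^{-w}\,\frac{k(s+w)}{k(s+c)}\,dw.$$
By log-convexity, the ratio $k(s+w)/k(s+c)$ is non-increasing in $s$ when $w<c$, and non-decreasing in $s$ when $w>c$. So $D'(s)/k(s+c)$ is non-increasing. It vanishes at $\log2$, and thus $D'\geq0$ on $(0,\log2]$ and $D'\leq0$ on $[\log2,\infty)$.
\end{proof}

This proves Lemma \ref{lem:line}, and with it Lemma \ref{lem:poly}, Proposition \ref{prop:hit} and Theorem \ref{thm:main}.

\section{Remarks and open questions}\label{section:remarks}

\subsection{Symmetric bodies}

Banaszczyk and Szarek \cite{BS97} conjectured that the balancing constant of a symmetric convex body is bounded by a function of its Gaussian measure $p$. This was proved in \cite{Sz24}, with the function $5r/\Psi^{-1}(p)$ for $p\leq\frac12$. The same deduction, starting from Theorem \ref{thm:main}, gives the best function in that range.

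\begin{cor}\label{cor:sym}
Let $K\subset\R^n$ be a symmetric convex body with $\gamma_n(K)=p\leq\frac12$. Then $\vb(B_2^n,K)\leq1/\Psi^{-1}(p)$, and this bound is sharp for all $n$ and $p$.
\end{cor}

\begin{proof}
The $S$-inequality of Lata\l a and Oleszkiewicz \cite{LO} states that, for such $K$, $\gamma_n(\lambda K)\geq\Psi(\lambda\Psi^{-1}(p))$ for all $\lambda\geq1$. Apply Theorem \ref{thm:main} to $\lambda K$ with $\lambda=r/\Psi^{-1}(p)$. Boxes approximating a slab of measure $p$ show sharpness.
\end{proof}

Theorem \ref{thm:cx}, applied to the norm with unit ball $K$, gives another sharp bound for symmetric convex bodies:
$$\vb(B_2^n,K)\leq\sqrt{\pi/2}\;\E\|G\|_K.$$
For $K=B_1^n$ the right-hand side is $n$, and the vectors $e_1,\ldots,e_n$ show that there is equality.

\subsection{The regime \texorpdfstring{$p>\frac12$}{p>1/2}}

For $p\in[\frac12,1)$, let $C(p)$ be the supremum of $\vb(B_2^n,K)$ over all $n$ and all closed convex $K\subset\R^n$ with $\gamma_n(K)\geq p$. Then
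\begin{equation}\label{eq:lower}
C(p)\geq\max\big\{1/\Psi^{-1}(p),\ \sqrt{\pi/2}\big\}.
\end{equation}
The first term comes from slabs. For the second, take $K=\lambda nB_1^n$ with $\lambda>\sqrt{2/\pi}$. Its measure tends to $1$ by the law of large numbers, while $\vb(B_2^n,K)=1/\lambda$.

Let $r_1\approx0.752$ be the solution of $R(r_1)=r_1$, and let $p_1=\Psi(r_1)\approx0.548$.

\begin{prop}\label{prop:largep}
We have $C(p)=1/\Psi^{-1}(p)$ for $\frac12\leq p\leq p_1$, and $C(p)=\sqrt{\pi/2}$ for $1-\frac1e\leq p<1$.
\end{prop}

\begin{proof}
For $\frac12\leq p\leq p_1$, the inequalities \eqref{eq:r} remain true when $r$ is replaced by $\Psi^{-1}(p)$, and Fact \ref{fact:section} holds at level $p$. Nothing else about $r$ was used in \S\S\ref{section:main}--\ref{section:hit}, so the proof of Theorem \ref{thm:main} applies with $p$ in place of $\frac12$.

Now let $\gamma_n(K)\geq1-\frac1e$. Gr\"unbaum's inequality in its log-concave form (see \cite{LV}) states that $\PP(\xi\leq\E\xi)\leq1-\frac1e$ for every real $\xi$ with a log-concave density. Using it in place of Lemma \ref{lem:line}, we obtain Lemma \ref{lem:poly} with $(\Delta,p_0)$ replaced by $(0,1-\frac1e)$. If a finitely supported $X\cx G$ avoided $K$, the separating polyhedron $P$ of \S\ref{section:hit} would satisfy $\gamma_n(K)<\gamma_n(P)\leq1-\frac1e$. This is impossible, so Theorem \ref{thm:cx} gives $\vb(B_2^n,K)\leq\sqrt{\pi/2}$.
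\end{proof}

\subsection{Comparison with Banaszczyk's transform}

The proof in \cite{Ban98} treats one vector $u$ at a time. It removes from $K$ the chords parallel to $u$ that are shorter than $2|u|$, extends the other chords by $|u|$ at both ends, and shows that the measure stays at least $\frac12$. The cones studied in \cite{Sz24} show that this step fails for $|u|=r$.

Indeed, let $K_\eta=\{x\in\R^2:|x_1|\leq r_\eta+\eta x_2\}$, with $r_\eta$ chosen so that $\gamma_2(K_\eta)=\frac12$. Then $r_\eta=r+O(\eta^2)$ as $\eta\downarrow0$. For $u=re_1$, the transform of $K_\eta$ therefore tends to the half-strip $\{|x_1|\leq2r,\ x_2\geq0\}$, whose measure is $\frac12\Psi(2r)<\frac12$.

\subsection{Open questions}

\begin{enumerate}
\item Is \eqref{eq:lower} an equality for $p_1<p<1-\frac1e$? In this range our results give only the upper bound $C(p)\leq1/r_1\approx1.33$.
\item Does Proposition \ref{prop:hit} hold for sets which are not centered? If so, the walk started at $x$ itself would find the signs of Theorem \ref{thm:main} with positive probability.
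\item Can one find, in polynomial time, signs achieving the constant $1/r+\eta$ for any fixed $\eta>0$? This calls for a quantitative form of Proposition \ref{prop:hit} and for an approximate version of the argument in \S\ref{section:main}.
\end{enumerate}

\section{Appendix}\label{section:appendix}

The first fact is the slicing step. It goes back to \cite{BS97}; see also \cite{DGLN,Sz24}. We use Ehrhard's inequality \cite{Ehr}: for convex sets $A,B\subset\R^n$ of positive measure and $0<\lambda<1$,
$$\Phi^{-1}\big(\gamma_n((1-\lambda)A+\lambda B)\big)\geq(1-\lambda)\,\Phi^{-1}(\gamma_n(A))+\lambda\,\Phi^{-1}(\gamma_n(B)).$$

\begin{fact}\label{fact:section}
Let $\frac12\leq p<1$, let $W\subset V$ be linear subspaces, and let $K\subset V$ be closed and convex with $\gamma_V(K)\geq p$. Then $\gamma_W(K\cap W)\geq p$.
\end{fact}

\begin{proof}
By induction we may assume that $V=W\oplus\R e$, where $e$ is a unit vector orthogonal to $W$. Put $\psi(z)=\Phi^{-1}\big(\gamma_W((K-ze)\cap W)\big)\in[-\infty,\infty]$, and consider the Ehrhard symmetral
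$$A=\{(s,z)\in\R^2:s\leq\psi(z)\}.$$
It is convex by Ehrhard's inequality. It is closed, because $\psi$ is upper semicontinuous by Fatou's lemma. Moreover $\gamma_2(A)=\gamma_V(K)\geq p$. Every closed half-plane of measure at least $p$ contains the disc of radius $\Phi^{-1}(p)\geq0$ about the origin. Since $A$ is an intersection of such half-planes (or the whole plane), it contains $(\Phi^{-1}(p),0)$. This means that $\psi(0)\geq\Phi^{-1}(p)$.
\end{proof}

\begin{fact}\label{fact:width}
Let $K\subset\R^n$ be a centered closed convex set of positive measure, and let $|\theta|=1$. Then $h_K(\theta)\geq\Psi^{-1}(\gamma_n(K))$.
\end{fact}

\begin{proof}
We may assume that $b=h_K(\theta)$ is finite. It is positive, since $K$ is centered and has positive measure. The function $1+\langle\theta,x\rangle/b$ is negative where $\langle\theta,x\rangle<-b$, and non-negative elsewhere. Hence
$$\gamma_n(K)=\int_K\Big(1+\frac{\langle\theta,x\rangle}b\Big)d\gamma_n(x)\leq\int_{-b}^b\Big(1+\frac sb\Big)\phi(s)\,ds=\Psi(b).\qedhere$$
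\end{proof}

\begin{fact}\label{fact:mills}
For $j\geq0$ and $x\in\R$, let $R_j(x)=\int_0^\infty s^je^{-xs-s^2/2}\,ds$. Then $R_0=R$ and $R_j'=-R_{j+1}$. Each $R_j$ is a decreasing, log-convex bijection from $\R$ onto $(0,\infty)$, and $R_{j+1}/R_j$ is decreasing.
\end{fact}

\begin{proof}
The identity $R_0=R$ is a change of variables. The formula for $R_j'$ follows by differentiating under the integral, and the limits at $\pm\infty$ follow by monotone and dominated convergence. The Cauchy--Schwarz inequality gives $R_{j+1}^2<R_jR_{j+2}$. This says that $R_{j+1}/R_j=-(\log R_j)'$ is decreasing.
\end{proof}

\end{document}
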